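# The critical Ising interface converges to SLE₃ in the natural parametrization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical spin Ising interface on $\delta\mathbb Z^2$, traversed at $c_*\delta^{-11/8}$ edges per unit time, converges to SLE₃ parametrized by Minkowski content. The same holds, with the same constant, for the macroscopic Ising loops and CLE₃. We also show that the probability that the interface uses a given edge is asymptotic to a constant times $\delta^{5/8}$ times the SLE₃ Green's function.

## 1. Introduction

The critical Ising model on $\mathbb Z^2$ gives a configuration the weight $(\sqrt2-1)^{\#\{\text{disagreeing edges}\}}$. We draw it on the square-octagon tiling. Each site carries an octagon with its spin, and each face carries a small square, always coloured $-$. The tiling edges between opposite signs form disjoint simple curves, called *contours*, oriented with $+$ on the left. This is the usual leftmost convention.

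Let $\mathbb M$ be the set of midpoints of lattice edges. The *length* of a contour is the number of points of $\mathbb M$ on it, that is, its number of dual edges.

Let $\Omega$ be a Jordan domain. Let $\Omega^\delta$ be bounded by a simple circuit of $\delta\mathbb Z^2$ that converges to $\partial\Omega$ uniformly up to reparametrization. Under *Dobrushin conditions* the circuit consists of a $+$ arc and a $-$ arc, meeting at $a^\delta\to a$ and $b^\delta\to b\ne a$. The interface $\gamma^\delta$ is the contour from $a^\delta$ to $b^\delta$.

Put $\alpha=5/8$. We use two known results.

**(K1)** As an unparametrized curve, $\gamma^\delta$ converges in law to chordal SLE₃ [CDHKS]. Under $+$ boundary conditions the contours converge to nested CLE₃ in the loop-matching metric [BH]. The limiting loops are simple, disjoint and inside $\Omega$, and finitely many exceed any given diameter.

**(K2)** Almost surely, an SLE₃ curve $\gamma$ has a Minkowski content measure
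$$\mathfrak m(f)=\lim_{\varepsilon\to0}\varepsilon^{-\alpha}\int f(z)\,1\{\operatorname{dist}(z,\gamma)\le\varepsilon\}\,dz,\qquad f\in C_c(\Omega).$$
It has no atoms and charges every subarc. Also $\mathbb P(\operatorname{dist}(z,\gamma)\le\varepsilon)\sim G_\Omega(z)\varepsilon^\alpha$ with $0<G_\Omega(z)<\infty$ ([LR]; see [Z] for general domains). CLE₃ loops are locally SLE₃ curves [SW], so they carry such a measure too.

The *natural parametrization* traverses each arc in a time equal to its $\mathfrak m$-mass.

To control the length near the boundary we use the following condition, which holds whenever the perimeters of $\Omega^\delta$ are bounded.

**(B)** For some $\alpha'>5/8$ and all $t\ge\delta$, at most $C\delta^{-2}t^{\alpha'}$ edge midpoints of $\overline{\Omega^\delta}$ lie within distance $t$ of $\partial\Omega^\delta$.

**Theorem.** There is an absolute constant $c_*\in(0,\infty)$ with the following properties. Let contours take time $\delta^{11/8}/c_*$ between consecutive edge midpoints.

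1. Under (B), $\gamma^\delta$ converges in law to naturally parametrized SLE₃ for the metric $|t_\gamma-t_{\gamma'}|+\sup_{s\in[0,1]}|\gamma(st_\gamma)-\gamma'(st_{\gamma'})|$, where $t_\gamma$ is the duration. In particular, $\delta^{11/8}\,\mathrm{length}(\gamma^\delta)\to c_*\mathfrak m(\Omega)$ in law. Without (B), the curve and its occupation measure converge jointly to $(\gamma,\mathfrak m)$, with the vague topology on measures.
2. Under $+$ boundary conditions, take any coupling in which the contours converge almost surely to CLE₃. Then each macroscopic loop converges in probability, modulo time shift, to its naturally parametrized limit.
3. If edge midpoints $x^\delta$ converge to $z\in\Omega$, then $\mathbb P(x^\delta\in\gamma^\delta)\sim\frac12c_*G_\Omega(z)\,\delta^{5/8}$.

### Previous results

Convergence to SLE with its natural time or measure was known for these models:

- loop-erased random walk ($\kappa=2$), by Lawler and Viklund [LV];
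- triangular-lattice percolation ($\kappa=6$), by Garban, Pete and Schramm [GPS] and Holden, Li and Sun [HLS], with the exact power due to Du, Gao, Li and Zhuang [DGLZ];
- FK interfaces in the unit square for $1\le q<4$ ($4<\kappa\le6$), in a recent OpenAI preprint [O].

The last result includes the FK-Ising curve, with limit SLE$_{16/3}$, but not the spin interface. For the spin interface, the best results I know are (K1) and Wu's arm exponents [W], which give $\delta^{5/8+o(1)}$ for two arms. To my knowledge all three parts of the theorem are new.

### Method

We follow the scheme that Gao, Li, Panov and Shiraishi [GLPS] use for random walk cut points. An inward coupling shows that the chance of hitting a point, given that a mesoscopic ball around it is hit, forgets the exterior. Points can then be replaced by balls in $L^2$.

Sections 2–5 carry this out for Ising contours. The separation argument adapts Kesten's [K], and our gates are relatives of the faces of [GPS] and the separating bands of [O]. Spin crossing estimates fail next to spins of the wrong sign, so every construction must keep track of the side from which a contour is approached.

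This proves convergence with a regularly varying speed. Section 6 shows that the speed is a pure power, by squeezing the spin martingale between two FK connection ratios.

## 2. Fences, stubs and links

Until Section 5 we use lattice units, with the origin at a point of $\mathbb M$. Let $B_r$ be the closed disc of radius $r$ about $0$, and put $K=1000$. Scales are assumed larger than a constant $R_0$, which may depend on the parameter $\eta$ below.

A *pinning* fixes the spins at all but finitely many sites, with only finitely many fixed to $-$. All contours are then closed loops. A *piece* is a subarc of a contour. Conditioning a given arc to be a piece amounts to pinning the octagons along it.

We use the Markov property, FKG, and two standard consequences of the FK crossing bounds [DHN, Theorem 1].

**(RSW)** If no site of $B(x,4r)$ is pinned to $-$, then with probability at least $c$ a nearest-neighbour $+$ circuit in $B(x,2r)$ surrounds $B(x,r)$.

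**(Mix)** Two pinnings without pins in $B_{2r}$ give comparable probabilities to every event in $B_r$.

For (RSW), take an open FK circuit inside a dual circuit and colour its cluster $+$. For (Mix), the partition function $Z(\xi,\omega)$ of the annulus is log-supermodular in its outer and inner boundary values. Its cross-ratios are therefore bounded by a power of $Z(+,+)/Z(+,-)$. This is the reciprocal of the wired FK probability of a dual circuit.

**Lemma 1 (fences).** Let $\ell$ be a curve of length at most $Lw$, and let $T$ be the set of sites within distance $w$ of it. Let $V\subset T$ satisfy:

- every pinned site of $V$ is $+$;
- every site of $V$ with a neighbour in $T\setminus V$ is pinned.

Given the spins outside $T$, with probability at least $c(L)$ there is a lattice path following $\ell$ within distance $w$ whose sites in $V$ are all $+$. If $\ell$ is a circle, the path can be taken closed. The same holds with the signs exchanged.

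*Proof.* Resetting $T\setminus V$ to $+$ does not change the conditional law on $V$. After this, $T$ has no $-$ pins. Apply (RSW) and FKG to a chain of overlapping annuli along $\ell$. ∎

We call such a path a *fence*. Usually $V=T\cap O$, where the region $O$ is bounded near $T$ by pinned pieces that show it their $+$ side. No other piece in $O$ can cross the fence, because the crossed lattice edge would have both ends in $V$.

A *stub* at radius $s$ is a piece, of either orientation, that has a tip $p\in\partial B_s$, does not meet $\partial B_s$ again, and ends on first reaching $\partial B(p,s/4)$. A pinned stub is *$\eta$-clean* if its own pins are the only pins in $B(p,\eta s)$.

Let $\mathcal N_s$ count the stubs at radius $s$. Let $\mathrm{Bad}_\eta(s)$ be the event that, for some stub $\zeta$, a piece disjoint from $\zeta$ and on the same closed side of $\partial B_s$ joins $B(p,2\eta s)$ to $\partial B(p,s/8)$. Both depend only on the spins in $B_{3s/2}\setminus B_{s/2}$.

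For a stub $\zeta$, let $\lambda$ be the radius of $B(p,s/4)$ normal to $\partial B_s$ on the side opposite to $\zeta$. The crosscut $\zeta\cup\lambda$ splits this disc into regions $O^+$ and $O^-$, facing the two sides of $\zeta$. We measure angles at $p$ from $\lambda$, with small positive angles in $O^+$. Apart from $p$, the sector of angles $[-\pi/3,\pi/3]$ lies strictly on the side of $\partial B_s$ opposite to $\zeta$.

**Lemma 2.** If there are no pins in $B_{2s-2}$, then $\mathbb E\mathcal N_s^2\le C$ and $\mathbb P(\mathrm{Bad}_\eta(s))\le C\eta^c$.

*Proof.* Each stub crosses, between its long sides, one of boundedly many rectangles of size $s/100\times3s/100$. Each crossing belongs to at most two stubs.

Order the crossings of one rectangle from left to right. Condition on the $k$th crossing and on the tiles meeting the part of the rectangle to its left. A fence along the midline, for the region to its right, excludes any further crossing. It exists with probability at least $c$. So the number of crossings has a geometric tail, which gives the first bound.

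Now pin one stub $\zeta$ and nothing more. Consider the arcs about $p$ with angles $[\pi/4,7\pi/4]$ and radii $t=2^{-i}s/16\ge4\eta s$, with tubes of width $t/100$. A $+$ fence for $O^+$ along any one of them excludes an offending piece in $O^+$. By Lemma 1, all these fences fail with probability at most $C\eta^c$. The same holds for $O^-$. Summing over $\zeta$ gives $\mathbb P(\mathrm{Bad}_\eta(s))\le C\eta^c\,\mathbb E\mathcal N_s$. ∎

**Lemma 3 (links).** Let $10s\le s'\le Ks$, with no pins in $\{s+2<|z|<s'-2\}$. Let $\zeta$ be an $\eta$-clean stub at radius $s$ lying inside $B_s$. Let $\zeta'$ be an $\eta$-clean stub at radius $s'$ lying outside $B_{s'}$. With probability at least $c(\eta)$ they lie on the same contour.

*Proof.* We construct disjoint curves $\ell^+$ and $\ell^-$. Near the tip $p$ of $\zeta$:

- $\ell^+$ comes in along the ray of angle $\pi/4$ to radius $\eta s/2$, then follows that circle to angle $7\pi/4$;
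- $\ell^-$ comes in along the ray of angle $-\pi/8$ to radius $\eta s/4$, then follows that circle to angle $-15\pi/8$.

Do the same at the tip $p'$ of $\zeta'$. Join corresponding rays through the annulus by curves of length $O(s)$, at distance at least $cs$ from each other and from its boundary.

Apply Lemma 1 to $\ell^+$ with width $c\eta s$. Take $V$ to be the tube minus its parts in $O^-\cap B(p,\eta s)$ and in the corresponding set at $p'$. The middle of the fence is in $V$ and its ends are not. It can leave $V$ only by crossing $\zeta$ or $\zeta'$. So it contains a $+$ path joining their $+$ sides. In the disjoint tube around $\ell^-$ we likewise join their $-$ sides.

The contour through $\zeta$ is a Jordan curve that crosses neither path. It therefore separates the two sides of $\zeta'$, and so contains $\zeta'$. ∎

## 3. Gates and arm estimates

A *datum at radius $R$* consists of a pinning with no pins in $B_{R-2}$ and a compact set $\mathcal S$ disjoint from the interior of $B_R$. Let $\Gamma$ be the union of the contours meeting $\mathcal S$, and put
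$$E_\rho=\{\Gamma\cap B_\rho\ne\emptyset\},\qquad\rho\ge0.$$
Thus $E_0=\{0\in\Gamma\}$. The datum is *$\eta$-clean* if it has an $\eta$-clean stub at radius $R$, lying outside $B_R$, that is surely part of $\Gamma$.

Let $A(\rho,R)$ be the event that a piece joins $B_\rho$ to $\partial B_R$; for $R\le\rho$ it is the sure event. Let $\Pi(\rho,R)$ be the supremum of its probability over pinnings with no pins in $B_{R-2}$, and write $\Pi(R)=\Pi(0,R)$. Then $\Pi(\rho,R)$ decreases in $R$, and $\mathbb P(E_\rho)\le\Pi(\rho,R)$ for every datum at radius $R$.

For $s\le R/K$, let $\Gamma^s$ be the part of $\Gamma$ found by following contours from $\mathcal S$, in both directions, until they first touch $B_s$. Let $X(s)$ be the pinning that reveals $\Gamma^s$ and all spins outside $B_{10s}$. It is a datum at radius $s$, and the conditional law given $X(s)$ is the Ising measure with that pinning. Moreover $X(s/K)$ extends $X(s)$, and
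$$X(s)\text{ is $\eta$-clean on }E_s\setminus\mathrm{Bad}_\eta(s).\tag{1}$$
Indeed, on $E_s$ the set $\Gamma^s$ contains a stub. Any other part of $\Gamma^s$ within $2\eta s$ of its tip, traced back towards $\mathcal S$, produces $\mathrm{Bad}_\eta(s)$.

A *gate* at scale $s$ is a triple $\mathfrak g=(\zeta_1,\zeta_2,\omega)$ with the following properties. The constant $\eta_0$ is fixed in Lemma 4.

- $\zeta_1$ and $\zeta_2$ are disjoint crossings of $\{s\le|z|\le100s\}$, inward and outward respectively, meeting its boundary only at their ends.
- When both are pinned, the two end stubs of $\zeta_1$ are $\eta_0$-clean.
- $\omega$ is a compatible configuration on $\{10s<|z|\le40s\}$ in which every piece crossing $\{20s\le|z|\le30s\}$ is part of $\zeta_1$ or $\zeta_2$.

At most one gate occurs at a given scale. If $\mathfrak g$ occurs, the end of $\zeta_1$ is joined to the start of $\zeta_2$ by an *inner arc* contained in $B_{30s}$.

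We say that $X(s)$ *displays* $\mathfrak g$ if $\mathfrak g$ occurs and $\zeta_1\subset\Gamma$. In that case $\zeta_1,\zeta_2\subset\Gamma^s$, so this is an event about $X(s)$. When it holds:

**(G)** $X(s)$ is $\eta_0$-clean, $\Gamma$ is the union of $\Gamma^s$ and the inner arc, and the conditional law of the inner arc depends only on $\mathfrak g$.

**Lemma 4.** There are $\eta_0>0$ and weights $w(\mathfrak g)\ge0$ with $\sum_{\mathfrak g}w(\mathfrak g)\ge c$ such that every $\eta$-clean datum at radius $Ks$ satisfies
$$\mathbb P(X(s)\text{ displays }\mathfrak g)\ge c(\eta)\,w(\mathfrak g).$$

*Proof.* Take any pinning with no pins in $B_{Ks-2}$. With probability at least $c$, a $+$ path and a $-$ path both cross $\{s/2\le|z|\le200s\}$. A contour separating them then supplies $\zeta_1$ and $\zeta_2$. By Lemma 2, we can choose $\eta_0$ so that, with probability at least $c/2$, this happens while $\mathrm{Bad}_{\eta_0}(s)$ and $\mathrm{Bad}_{\eta_0}(100s)$ both fail. The pair then has the first two properties of a gate.

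Pin any such pair. It cuts the annulus into a $+$ region and a $-$ region. Closed fences for these regions along $\partial B_{23s}$ and $\partial B_{27s}$ give the third property, with conditional probability at least $c$. The resulting events are disjoint for different pairs. Summing over pairs, some gate occurs with probability at least $c$.

Let $w(\mathfrak g)$ be the infimum of the probability of $\mathfrak g$ over these pinnings. By (Mix), $\sum w\ge c$. Finally, given $\mathfrak g$, Lemma 3 links $\zeta_1$ to the clean stub of the datum. ∎

**Proposition 5.** Uniformly in $\rho\ge0$:

(a) Every $\eta$-clean datum at radius $R$ has $\mathbb P(E_\rho)\ge c(\eta)\Pi(\rho,R)$.

(b) $\Pi(\rho,KR)\ge c_2\Pi(\rho,R)$.

(c) $\Pi(\rho,s)\Pi(s,R)\le C\,\Pi(\rho,R)$ for $\rho\le s\le R$.

*Proof.* Let $m(\rho,R)$ be the infimum of $\mathbb P(E_\rho)$ over $\eta_0$-clean data at radius $R$. Lemma 4 and (G) give
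$$m(\rho,Ks)\ge c_1m(\rho,s).\tag{2}$$

Let $s\ge2\rho$. On $A(\rho,Ks)\setminus\mathrm{Bad}_\eta(s)$ there is a crossing $\zeta$ from $\partial B_s$ to $B_\rho$ whose outer stub is $\eta$-clean when $\zeta$ is pinned. By (Mix) and Lemma 3, the probability of each such $\zeta$ is at most $C_\eta\mathbb P'(\zeta\subset\Gamma)$, where $\mathbb P'$ comes from any $\eta_0$-clean datum at radius $Ks$. Different crossings have different stubs. Conditioning on the spins outside $B_{s/2}$, we get, for every $n$,
$$\sum_\zeta\mathbb P'(\zeta\subset\Gamma)\le\mathbb E'[\mathcal N_s;E_\rho]\le n\,\mathbb P'(E_\rho)+\frac Cn\,\Pi(\rho,s/2).$$
The same conditioning bounds the contribution of $\mathrm{Bad}_\eta(s)$ by $C\eta^c\Pi(\rho,s/2)$. Choose first $\eta$ and then $n$. For a large constant $R_1$ we obtain
$$\Pi(\rho,R)\le C\,m(\rho,R)+\tfrac12c_1^2\,\Pi(\rho,R/K^2),\qquad R\ge K^2(\rho\vee R_1).$$
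By (2), the ratio $U=\Pi/m$ satisfies $U(R)\le C+\frac12U(R/K^2)$ in this range.

For smaller $R$ we have $m\ge c$. To see this, apply (2) at most twice to reduce to $R\le\rho$ or $R\le R_1$. In the first case $m=1$. In the second, pin a straight piece from $0$ to $\partial B_{R/10}$, at bounded cost, and use Lemma 3.

Hence $\Pi\asymp m$. Now (b) follows from (2), and (a) from Lemma 4.

For (c), by (b) we may assume $R\ge Ks$. Take an $\eta_0$-clean datum at radius $R$. Put $s_j=K^js$ for $0\le j\le J$, with $J$ maximal such that $s_J\le R/K$. Choose $\eta$ so that the bound $\epsilon=C\eta^c$ of Lemma 2 is at most $c_2/2$. Let $p_j$ be the probability that $X(s_j)$ is $\eta$-clean. Decomposing according to the smallest such $j$, and using (1),
$$c\,\Pi(s,R)\le\mathbb P(E_s)\le\sum_jp_j\epsilon^j+\epsilon^{J+1}.$$
By (a) and (b),
$$c\,p_jc_2^j\,\Pi(\rho,s)\le\mathbb P(E_\rho)\le\Pi(\rho,R),\qquad c_2^{J+2}\,\Pi(\rho,s)\le\Pi(\rho,R).$$
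Multiply the first display by $\Pi(\rho,s)$ and sum the geometric series. ∎

## 4. Replacing points by balls

Write $s_k=R/K^k$ and $X_k=X(s_k)$.

**Lemma 6 (inward coupling).** There is $u\in(0,1]$ with the following property. Let $R_0\le\rho\le r\le R$, and let $n$ be maximal with $s_n\ge r$. Take two data at radius $R$ that give $E_\rho$ probabilities $p,p'>0$. Their laws conditioned on $E_\rho$ can be coupled so that $X_k$ and $X_k'$ display the same gate for some $k\le n$, with equal inner arcs, except with probability
$$C(r/R)^u\,\Pi(\rho,R)\,(1/p+1/p').$$

*Proof.* Put $\epsilon=C\eta^c$ as above. For $I\subset\{1,\dots,n\}$ we claim
$$\mathbb P\Big(A(\rho,R)\cap\bigcap_{k\in I}\mathrm{Bad}_\eta(s_k)\Big)\le(C\epsilon)^{|I|}\,\Pi(\rho,R).$$
Use induction on $|I|$. If $s$ is the largest scale involved, condition outside $B_{2s-2}$ and then outside $B_{s/2}$. Then apply $\Pi(\rho,s/2)\Pi(2s,R)\le C\Pi(\rho,R)$, which follows from Proposition 5.

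Fix $\eta$ so small that $2(C\epsilon)^{1/4}\le1/2$. By (1) and a union bound, the conditional probability that at least $n/4$ of the $X_k$ are not $\eta$-clean is at most $2^{-n}\Pi(\rho,R)/p$. The same holds for $X'$ with $p'$.

Under the conditioning, $(X_k)$ is a Markov chain. If $X_k$ is $\eta$-clean, Lemma 4 and Proposition 5 give
$$\mathbb P(X_{k+1}\text{ displays }\mathfrak g\mid X_k,E_\rho)\ge c\,w(\mathfrak g)\,\frac{m(\rho,s_{k+1})}{\Pi(\rho,s_k)}\ge c'w(\mathfrak g).$$
Couple the chains step by step. Whenever both are clean, we can make them display the same gate at the next step with probability at least $c$. After such a match, use (G) to make the inner arcs equal.

Outside the two exceptional events there are at least $n/2-1$ attempts. The probability that so many attempts all fail is at most $(1-c)^{n/2-1}$. Since $\Pi(\rho,R)/p\ge1$, the bound follows. ∎

**Proposition 7.** For $\rho\ge R_0$ there is $\beta(\rho)\in[0,\Pi(\rho)]$ such that every datum at radius $R\ge\rho$ satisfies
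$$|\mathbb P(E_0)-\beta(\rho)\,\mathbb P(E_\rho)|\le C(\rho/R)^u\,\Pi(R).$$

*Proof.* Put $q=\mathbb P(E_0\mid E_\rho)$. The event $E_\rho$ is determined outside $B_{\rho-2}$, so $q\le\Pi(\rho)$ for every datum at radius at least $\rho$, including each $X_k$. The values $q(X_k)$ form a martingale under the conditioning. Stop the coupling of Lemma 6, with $r=\rho$, at the match or at step $n$. This gives
$$|q-q'|\le C(\rho/R)^u\,\Pi(\rho)\,\Pi(\rho,R)\,(1/p+1/p').\tag{3}$$

Choose $\eta_0$-clean data at the radii $2^j\rho$, with values $q_j$. By (3) and Proposition 5, $|q_{j+1}-q_j|\le C2^{-ju}\Pi(\rho)$. Let $\beta(\rho)=\lim q_j$.

For a general datum with $p>0$, take $2^j\rho\le R<2^{j+1}\rho$ and compare it with the $j$th datum by (3). Multiply by $p$ and use Proposition 5(c). The case $p=0$ is trivial. ∎

For $x\in\mathbb M$ define
$$Y_x=1\{x\in\Gamma\}-\beta(\rho)\,1\{\operatorname{dist}(x,\Gamma)\le\rho\}.$$

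**Proposition 8.** Suppose that $R_0\le\rho\le R\le|x-y|/3$, and that the pinning and $\mathcal S$ form a datum at radius $R$ around both $x$ and $y$. Then
$$|\mathbb E\,Y_xY_y|\le C(\rho/R)^{u/2}\,\Pi(R)^2.$$

*Proof.* Put $\hat Y=1_{A(0,R)}+\beta(\rho)1_{A(\rho,R)}$, with the arm events centred at $y$. Then $|Y_y|\le\hat Y$ and $\mathbb E\hat Y\le C\Pi(R)$. Condition on the spins outside $B(x,R)$, which determine $\hat Y$. Explore $X_1,\dots,X_n$ around $x$, with $n$ as in Lemma 6 for $r=\sqrt{\rho R}$.

Suppose the first displayed gate is at step $k$. This has probability at most $\Pi(s_k,R)$. By (G), $X_k$ then determines $Y_y$. By Proposition 7,
$$|\mathbb E[Y_x\mid X_k]|\le C(\rho/s_k)^u\,\Pi(s_k).$$
Summing over $k$, these cases contribute at most $C(\rho/r)^u\Pi(R)\hat Y$.

If no gate is displayed, then $Y_x=0$ unless $E_r$ occurs. Apply Lemma 6 to two copies of the same datum conditioned on $E_r$. It shows that $E_r$ occurs without a displayed gate with probability at most $C(r/R)^u\Pi(r,R)$. This event is determined outside $B(x,r-2)$. Given those spins, the mean of $|Y_x|$ is at most $\Pi(r)+\beta(\rho)\Pi(\rho,r)\le C\Pi(r)$. So this case contributes at most $C(r/R)^u\Pi(R)\hat Y$.

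Taking expectations finishes the proof. ∎

## 5. Convergence with a regularly varying speed

For a Dobrushin interface, pin all spins beyond the boundary circuit to $+$ and take $\mathcal S=\{a^\delta\}$. Inside the domain, $\Gamma$ is then the interface.

### The normalization

For odd $N$, let $\mathbb P_N$ be the Dobrushin measure on $[0,N]^2$ with sign changes at the midpoints of the top and bottom sides. Move the origin to the midpoint of a vertical edge nearest the centre, and put $h(N)=\mathbb P_N(E_0)$. Extend $h$ to real $N$ by rounding. Let $G_0$ be the Green's function of the unit square at its centre.

By (K1) and (K2), $\mathbb P_N(E_s)\ge c$ for $s=N/(3K)$. By (1) and Lemma 2, $X(s)$ is $\eta$-clean with probability at least $c/2$, for a fixed small $\eta$. Proposition 5 then gives
$$\mathbb P_N(E_\rho)\asymp\Pi(\rho,N),\qquad h(N)\asymp\Pi(N).\tag{4}$$
So Proposition 7 yields
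$$\beta(\rho)\,\mathbb P_N(E_\rho)=h(N)\big(1+O((\rho/N)^u)\big).\tag{5}$$
Taking $\rho=\varepsilon N$ and using (K1) and (K2),
$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\Big|\frac{G_0\,\varepsilon^\alpha\beta(\varepsilon N)}{h(N)}-1\Big|=0.\tag{6}$$

Apply (6) to $(\varepsilon,N)$ and to $(\varepsilon/t,tN)$. This shows $h(tN)/h(N)\to t^{-\alpha}$. Potter's bounds for regularly varying functions give, for every $\nu>0$,
$$c_\nu(r/R)^{\alpha+\nu}\le\Pi(R)/\Pi(r)\le C_\nu(r/R)^{\alpha-\nu},\qquad1\le r\le R.\tag{7}$$
In a general domain, with $N=1/\delta$, Proposition 7, (6), (K1) and (K2) give
$$\mathbb P(x^\delta\in\gamma^\delta)/h(N)\to G_\Omega(z)/G_0.\tag{8}$$

### Occupation measures

Put $v(N)=2N^2h(N)/G_0$. Let $\mu^\delta$ give mass $1/v(N)$ to $\delta x$ for each $x\in\Gamma\cap\mathbb M$.

Let $f$ be continuous and supported at a fixed positive distance from the rescaled pins and the rescaled $\mathcal S$. Take $\rho=\varepsilon N$. For $\delta x,\delta y$ in the support of $f$, let $R=\min(c_fN,\max(1,|x-y|/3))$. Then
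$$|\mathbb E\,Y_xY_y|\le C(\rho/R)^{u/2}\Pi(R)^2\le C\varepsilon^{u/2}(N/R)^{4/3+u/2}h(N)^2.$$
For $R\ge\rho$ the first inequality is Proposition 8. For $R<\rho$ it follows from
$$\mathbb E|Y_xY_y|\le C\Pi(R)^2+2\beta(\rho)\Pi(\rho)+\beta(\rho)^2\le C'\Pi(R)^2.$$
The second inequality is (7). Since $4/3+u/2<2$, summation gives
$$\mathbb E\Big[\Big(\frac1{v(N)}\sum_xf(\delta x)Y_x\Big)^2\Big]\le C_f\,\varepsilon^{u/2}.\tag{9}$$

Work in a coupling where, near the support of $f$, the set $\delta\Gamma$ converges almost surely to a set $\Gamma_\infty$ that is an SLE₃ curve or a finite union of CLE₃ loops. The set $\mathbb M$ has density $2$, and positive level sets of a distance function have zero area. Hence
$$\frac1{2N^2}\sum_xf(\delta x)\,1\{\operatorname{dist}(x,\Gamma)\le\varepsilon N\}\to\int f(z)\,1\{\operatorname{dist}(z,\Gamma_\infty)\le\varepsilon\}\,dz.$$
Let $\delta\to0$ and then $\varepsilon\to0$. By (6), (9) and (K2),
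$$\mu^\delta(f)\to\mathfrak m(f)\quad\text{in probability}.\tag{10}$$

For the interface this is vague convergence. Now assume (B) and choose $\nu<\alpha'-\alpha$. A midpoint at distance $d$ from the boundary is visited with probability at most $\Pi(dN)$. By (7) and a dyadic sum, the expected $\mu^\delta$-mass within distance $t$ of the boundary is at most $Ct^{\alpha'-\alpha-\nu}$. So $\mathfrak m(\Omega)<\infty$, and $\mu^\delta\to\mathfrak m$ weakly, in probability.

For loops, let $\mathcal S$ range over a countable dense family of closed discs to which almost surely no CLE₃ loop is tangent. For each centre this excludes only countably many radii. By (K1), (10) applies to each disc.

Given a loop $\ell$ and $z\in\ell$, choose a disc that meets $\ell$ and avoids $z$. By local finiteness and disjointness, $\Gamma_\infty$ coincides with $\ell$ near $z$. For small $\delta$, the set $\delta\Gamma$ coincides there with the discrete loop matched to $\ell$. A partition of unity now gives weak convergence of the measure of each loop.

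### Parametrizations

Pass to a subsequence along which the curves and measures converge almost surely. Parametrize the curves on $[0,1]$, or on the circle, so that they converge uniformly, and pull the measures back.

The limit curve is injective, so every limit point of the pulled-back measures is the pull-back of $\mathfrak m$. Its distribution function is continuous and strictly increasing. Hence the discrete clocks and their inverses converge uniformly.

This proves parts 1 and 2 with speed $v(1/\delta)$. In view of (8), the whole theorem follows, with $c_*=2A/G_0$, from the next proposition.

## 6. The exact power

**Proposition 9.** There are $A,c>0$ such that $h(N)=AN^{-5/8}(1+O(N^{-c}))$.

Let $\Lambda=\delta^{-v}$, where the constant $v>0$ will be fixed small enough, and let $r$ be a small constant times $1/\Lambda$. We write $O_*$ for a quantity bounded by $C\Lambda^C\delta^c$, with exponents independent of $v$.

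We use the Beurling estimate in two standard forms. First, a Brownian motion or random walk at distance $d$ from the boundary of a simply connected domain travels distance $d'$ before exiting with probability at most $C(d/d')^c$. Second, suppose the domain contains the half-disc $B_r\cap\mathbb H$, and map it to the unit disc with $ir/2\mapsto0$. Then a curve of diameter $d$ has an image of diameter at most $C(d/r)^{1/2}$.

### 6.1 Boundary correlations

**Lemma 10.** Let $\mathcal P$ be a Jordan polygon of diameter at most $2$, made of squares of $\delta\mathbb Z^2$, that agrees with $\mathbb H$ in $B_r$. Let $a$ be a boundary vertex outside $B_r$. Let $F:\mathcal P\to\mathbb H$ be conformal with $F(a)=\infty$, $F(0)=0$ and $F'(0)=1$. The critical Ising model on the vertices of $\mathcal P$, with free boundary conditions, satisfies
$$\frac{\langle\sigma_a\sigma_x\rangle}{\langle\sigma_a\sigma_0\rangle}=F'(x)^{1/2}+O_*,\qquad x\in\delta\mathbb Z,\ |x|\le r/10.$$

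*Proof. Step 1: replacing $a$ by an arc.* For a boundary arc $I$ avoiding $0$ and $x$, identify the spins of $I$. Put $P_x=\langle\sigma_I\sigma_x\rangle_I$ and $Q(I)=P_x/P_0$. Adding the next boundary vertex $j$ to $I$ multiplies the weights by $(1+\sigma_I\sigma_j)/2$. Therefore
$$Q(I\cup\{j\})=\frac{\langle\sigma_I\sigma_x\rangle_I+\langle\sigma_j\sigma_x\rangle_I}{\langle\sigma_I\sigma_0\rangle_I+\langle\sigma_j\sigma_0\rangle_I}.$$

Four boundary spins of a planar graph, in cyclic order, satisfy the Pfaffian identity [GBK]
$$\langle1234\rangle=\langle12\rangle\langle34\rangle-\langle13\rangle\langle24\rangle+\langle14\rangle\langle23\rangle.$$
With Griffiths' inequality this gives $\langle14\rangle\langle23\rangle\ge\langle13\rangle\langle24\rangle$. Apply this to $I,j,x,0$. It shows that $Q$ increases as $I$ grows in one direction and decreases as $I$ grows in the other.

Hence $Q(\{a\})$ lies between the values of $Q$ at the arcs $F^{-1}[L,\infty]$ and $F^{-1}[-\infty,-L']$. We choose their endpoints to be vertices with $L,L'\asymp\delta^{-w}$, for a small constant $w$. This is possible by the second Beurling estimate. By symmetry it suffices to treat $I=F^{-1}[L,\infty]$.

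*Step 2: two discrete harmonic measures.* The quantity $P_x$ is the FK probability that $x$ is connected to the wired arc $I$. Put $\varkappa=(1+\sqrt2)/2$. We use the following properties of Smirnov's FK observable [S; CS; DHN, §§2–3], with the boundary conductance $1/\varkappa=2(\sqrt2-1)$ as in [CDH, §3.1].

- Its values on the four medial edges around a medial vertex are the projections of one complex number onto four lines at successive angles $\pi/4$.
- Along the free arc its modulus is $P_x$, and its phase is determined by the boundary winding.
- There is a function $H$ on vertices and faces such that $H(\text{vertex})-H(\text{face})$ is the squared modulus on the medial edge between them. It equals $1$ on $I$ and $0$ on the outer faces along the free arc. Thus $H(x)=P_x^2$.
- We have $H\le h_\bullet$ on vertices and $H\ge h_\circ$ on faces.

Here $h_\bullet$ is the probability that the walk on vertices reaches $I$ before jumping out across the free arc. Likewise, $h_\circ$ is the probability that the walk on faces jumps out across $I$ before reaching an outer face along the free arc. These outward jumps have rate $1/\varkappa$, and all other jumps have rate $1$.

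Let $f$ be the face above the edge $[x,x+\delta]$. At the midpoint of this edge, two projections at angle $\pi/4$ equal $P_x$ and $P_{x+\delta}$. So the projection between $x$ and $f$ has modulus $|\sqrt2P_x-P_{x+\delta}|$, and
$$H(f)=2\sqrt2P_xP_{x+\delta}-P_x^2-P_{x+\delta}^2\le P_xP_{x+\delta}/\varkappa.$$
Consequently
$$P_x^2\le h_\bullet(x),\qquad P_xP_{x+\delta}\ge\varkappa\,h_\circ(f).\tag{11}$$

*Step 3: the two bounds match.* Let $\omega$ be the Brownian harmonic measure of $I$. Start either walk in $B_{r/2}$. By strong approximation, couple it with a Brownian motion to within $\delta^{1/2}$ until they come within $2\delta^{1/2}$ of the boundary.

Except with probability $O(\delta^c)$, both then stop within distance $\delta^{1/4}$. The modified rates do not affect this, since each boundary visit stops the walk with probability bounded below. The two exit points then have conformal distance $O_*$. They are classified differently only if the Brownian exit is that close to an endpoint of $I$, which has probability $O_*$. So $h_\bullet$ and $h_\circ$ equal $\omega+O_*$ in $B_{r/2}$.

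Extend $\omega$ by odd reflection across the real axis. In the half-disc, the function $\omega(\cdot+i\varkappa\delta)$ on vertices and the function $\omega(\cdot+i\delta/2)$ on faces satisfy the equations of the respective walks up to $O(\delta^3/r^3)$. This includes the boundary row.

A walk started next to $x$ reaches $\partial B_{r/2}$ with probability $O(\delta/r)$. It makes $O(r/\delta)$ steps on average before doing so or stopping. Optional stopping gives
$$h_\bullet(x)=\varkappa\delta\,(\partial_y\omega(x)+O_*),\qquad h_\circ(f)=\delta\,(\partial_y\omega(x)+O_*).$$
By (11), $P_x^2=\varkappa\delta(\partial_y\omega(x)+O_*)$. Since $\partial_y\omega(x)=F'(x)/(\pi(L-F(x)))$,
$$Q(I)=F'(x)^{1/2}+O(1/L)+L\cdot O_*.$$
Taking $w$ small proves the lemma. ∎

### 6.2 The driving function

Rescale the reference square to $\Omega=(-\frac12,\frac12)\times(0,1)$, with $\delta=1/N$, $a=i$ and $b=0$. Let $\varphi:\Omega\to\mathbb H$ be the conformal map sending $a$, $b$, $i/2$ to $0$, $\infty$, $i$. It is odd on the bottom side, and $\varphi(z)\sim-k/z$ at $0$ for some $k>0$.

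After $n$ tiling edges of the interface, let $\Omega_n$ be the slit domain. Let $t_n$, $g_n$ and $W_n$ be the Loewner time, map and driving value of its image under $\varphi$. Let $\tau_0$ be the first step that meets $\{|\varphi|\ge\Lambda\}$. Up to $\tau_0$ the curve avoids $B_{2r}$, and $|W|+\sqrt t\le C\Lambda$. By the Beurling estimate, each step changes $W$ and $t$ by $O_*$.

Move the sign change on the bottom side from $0$ to $x\in\delta\mathbb Z$, where $|x|\le r/10$. Let $M_n(x)$ be the ratio of the new and old partition functions, with the first $n$ steps pinned. It is a constant times a likelihood ratio, hence a martingale up to $\tau_0$.

Only the component of free sites next to $b$ contributes to this ratio. The squares centred at its sites form a polygon $\mathcal P_n\subset\Omega_n$. It is a Jordan polygon because the pinned set is nearest-neighbour connected. By planarity, the signs around it change only at $i\delta/2$ and at one other vertex $a_n$. By Kramers–Wannier duality, $M_n(x)$ is exactly the ratio in Lemma 10 for $(\mathcal P_n,a_n)$, translated down by $\delta/2$. Let $F$ be the corresponding map.

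We compare $F$ with $F_n=-k/(g_n\circ\varphi-W_n)$, the map normalized in the same way for $\Omega_n$. The functions $\arg F/\pi$ and $\arg F_n/\pi$ are the harmonic measures of boundary arcs of the same sign. Each side of $\mathcal P_n$ is joined within $\Omega_n$ to the boundary arc of its own sign by a path of length $O(\delta)$. As in Step 3, the two Beurling estimates give $\arg F-\arg F_n=O_*$ on $\partial B_{r/2}$.

By reflection, $\log(F/F_n)$ is holomorphic in $B_{r/2}$, and it vanishes at $0$. So $F'=F_n'+O_*$ on $B_{r/10}$. With $y=\varphi(x)$, expansion at infinity now gives
$$\frac{M_n(x)}{F_0'(x)^{1/2}}=\frac{y\,g_n'(y)^{1/2}}{g_n(y)-W_n}+O_*=1+\frac{W_n}y+\frac{W_n^2-3t_n}{y^2}+O\Big(\frac{\Lambda^3}{|y|^3}\Big)+O_*.$$

Choose $|y|\asymp\Lambda\delta^{-w'}$ with $w'$ small, and add and subtract the formulas for $\pm x$. This shows that $W_n$ and $W_n^2-3t_n$ are each within $O_*$ of a martingale. So increments between any two stopping times bounded by $\tau_0$ satisfy
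$$\mathbb E[\Delta W\mid\text{past}]=O_*,\qquad\mathbb E[(\Delta W)^2-3\Delta t\mid\text{past}]=O_*.\tag{12}$$
This use of an observable follows [LSW, BJK].

### 6.3 The Green's function martingale

Let $z_0$ be the central edge midpoint, and let $\varepsilon=\rho/N$. Let $\tau$ be the first step that meets $B(z_0,\varepsilon)$, so that $E_\rho=\{\tau<\infty\}$. Put
$$Z=g_n(\varphi(z_0))-W_n=x+iy,\qquad J=\log|g_n'(\varphi(z_0))|,\qquad S=y/|Z|.$$
Let $\tau_1$ be the first step with $y\le\Lambda^{-200}$, and let $\bar\tau=\tau\wedge\tau_0\wedge\tau_1$. For SLE₃, the generator of $(Z,J)$ is
$$\mathcal L=\tfrac32\partial_x^2+\frac{2x}{|Z|^2}\partial_x-\frac{2y}{|Z|^2}\partial_y-2\operatorname{Re}(Z^{-2})\,\partial_J.$$

Let $\Psi$ be a finite sum of functions $e^{lJ}y^m|Z|^{-q}$ with fixed exponents. We claim that
$$\mathcal L\Psi\le0\quad\Longrightarrow\quad\mathbb E\Psi_{\bar\tau}\le\Psi_0+O_*.\tag{13}$$
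Up to $\bar\tau$, the derivatives of $\Psi$ of order at most three are bounded by $\Lambda^C$, since $|dJ/dt|\le-d\log y/dt$. Choose $\theta=\delta^c$ so that the errors in (12), and the single-step changes, are at most $\theta^3$. Cut time into blocks, ending a block when $|\Delta W|\ge\theta$ or $\Delta t\ge\theta^2$.

Each complete block has $(\Delta W)^2+\Delta t\ge\theta^2$. So by (12) the expected number of blocks is $O(\Lambda^2\theta^{-2})$. On each block, Taylor's formula gives
$$\Delta\Psi=-\Psi_x\Delta W+\tfrac12\Psi_{xx}\big((\Delta W)^2-3\Delta t\big)+\mathcal L\Psi\,\Delta t+O(\Lambda^C\theta^3).$$
Summing and using (12) proves (13).

Direct computation gives, for $\Psi=e^{lJ}y^m|Z|^{-q}$,
$$|Z|^2\mathcal L\Psi/\Psi=\tfrac q2-2m+2l+\big(q(\tfrac{3q}2-1)-4l\big)(1-S^2).\tag{14}$$
This vanishes for $(l,m,q)=(\frac58,\frac{25}{24},\frac53)$. That function is a constant multiple of
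$$\mathcal G_n=\operatorname{crad}(z_0;\Omega_n)^{-\alpha}S^{5/3},$$
where crad is the conformal radius. Applying (13) to $\pm\mathcal G$ gives $\mathbb E\mathcal G_{\bar\tau}=\mathcal G_0+O_*$. Also $\mathcal G\le C\varepsilon^{-\alpha}S^{5/3}$ up to $\tau$.

*Removing $\tau_1$.* Put $f_1=S^{-1/100}|Z|^{-1/6}$ and $f_2=S^{1/2}|Z|^{-1/6}$. By (14),
$$|Z|^2\mathcal Lf_1\le S^2f_1/6\le f_2/6,\qquad|Z|^2\mathcal Lf_2=-\tfrac23f_2.$$
So (13) applies to $f_1+f_2$. When $\bar\tau=\tau_1$ we have $f_1\ge c\Lambda$. Hence $\mathbb P(\bar\tau=\tau_1)\le C/\Lambda$.

*Removing $\tau_0$.* At $\tau_0$ the curve cuts $\{|\varphi|<\Lambda\}$ into a $+$ region and a $-$ region. Brownian motion from $z_0$ must come within $C/\Lambda$ of $b$ to reach boundary of the opposite sign. So $S\le C/\Lambda$ at that time.

To reach $B(z_0,\varepsilon)$ afterwards, the interface must cross $\{C/\Lambda<|z|<1/8\}$ inside one of the two regions. Apply Lemma 1 to each region, along dyadic circles about $b$. This gives $\mathbb P(\tau_0<\tau<\infty)\le C\Lambda^{-c}$.

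Altogether,
$$\mathbb E_N[\mathcal G_\tau;E_\rho]=\mathcal G_0+O(\varepsilon^{-\alpha}\Lambda^{-c})+O_*.$$
Fix $v$ small, and then $v'>0$ much smaller. For $\varepsilon\asymp N^{-v'}$, put $k_N=\mathbb E_N[\varepsilon^\alpha\mathcal G_\tau\mid E_\rho]$. We have shown
$$k_N\,\mathbb P_N(E_\rho)=\operatorname{crad}(i/2;\Omega)^{-\alpha}\,(\rho/N)^\alpha\,\big(1+O(N^{-c})\big).\tag{15}$$

### 6.4 Proof of Proposition 9

We compare neighbouring scales, in the spirit of [DGLZ]. Take odd $N\le N'\le3N$, and use the same $\rho=N^{1-v'}$ for both squares. In lattice units,
$$\varepsilon^\alpha\mathcal G_\tau=(\rho/\operatorname{crad})^\alpha S^{5/3}.$$
This is a bounded functional of the slit domain, and $S$ is the sine of $\pi$ times the harmonic measure of the $+$ side.

By (4) and Lemma 6, the two conditioned interfaces can be coupled to share a gate and its inner arc at a scale at least $c\sqrt{\rho N}$, except with probability $O(\varepsilon^{u/2})$. On that event the two slit domains, with their signs, agree in the disc of that radius.

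Recall that $\log\operatorname{crad}$ is the mean logarithmic distance to the Brownian exit point. Brownian motion from the centre reaches distance $s$ before exiting with probability at most $C(\rho/s)^c$. Hence the two values of $S$, and the two values of $\log\operatorname{crad}$, differ by $O(\varepsilon^c)$. So $|k_N-k_{N'}|\le C\varepsilon^{c_3}$ for some $c_3>0$.

By (4), Proposition 5(c) and (7),
$$\mathbb P_N(E_\rho)\le C\,\Pi(N)/\Pi(\rho)\le C\varepsilon^{\alpha-c_3/2}.$$
Then (15) gives $k_N\ge c\varepsilon^{c_3/2}$, and so $k_{N'}/k_N=1+O(N^{-c})$.

Now apply (5) and (15) to both squares. The factor $\beta(\rho)$ cancels, leaving
$$\frac{(N')^\alpha h(N')}{N^\alpha h(N)}=1+O(N^{-c}).$$
These errors are summable along powers of $3$. Hence $\log(N^\alpha h(N))$ converges to a finite limit at a polynomial rate. This proves Proposition 9 and the theorem. ∎
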